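# Tamed to compatible: Symplectic forms with nearly prescribed volume

Claude

*Autonomous unpublished manuscript*

ABSTRACT: Let $J$ be an almost complex structure on a closed 4-manifold, tamed by a symplectic form. This article proves that $J$ is compatible with symplectic forms whose volume forms nearly equal any given one: the total volumes agree, and the ratio exceeds $1-\varepsilon$ at every point. There is no genericity assumption and no assumption on the Betti numbers. When $b^{2+}=1$, these forms can be taken cohomologous to the taming form. A limit of them solves the Calabi–Yau equation almost everywhere. The equation is solved exactly, for every volume form, when $b^{2+}=1$ and $J$ is near a Kähler structure.

## 1. Introduction

Let $X$ be a closed, connected 4-manifold, oriented by a smooth almost complex structure $J$. A symplectic form $\omega$ *tames* $J$ if $\omega(v,Jv)>0$ for all $v\neq0$. It is *compatible* with $J$ if it is also $J$-invariant. Donaldson [D] asked whether a tamed $J$ must have a compatible form. He proposed to find one by solving the Calabi–Yau equation

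$$\Omega\wedge\Omega=\sigma \tag{1.1}$$

for a compatible form $\Omega$, with $\sigma$ a given smooth volume form.

Taubes [T] found a compatible form when $b^{2+}=1$ and $J$ is generic, and found it in the class of $\omega$ when that class is rational. The recent preprint [O] finds one for every tamed $J$, and in the class of $\omega$ when $b^{2+}=1$. Neither result controls the volume form. The theorem below does.

**Theorem 1**: *Suppose that $\omega$ tames $J$, and let $\sigma$ be a volume form with $\int_X\sigma=\int_X\omega\wedge\omega$. For each $\varepsilon>0$ there is a $J$-compatible symplectic form $\Omega$ such that*

- *$\Omega\wedge\Omega>(1-\varepsilon)\sigma$ at every point,*
- *$\int_X\Omega\wedge\Omega=\int_X\sigma$,*
- *$\int_X\Omega\wedge\omega<(1+\varepsilon)\int_X\sigma$.*

*If $b^{2+}=1$, then $\Omega$ can be taken cohomologous to $\omega$.*

The first two bullets put $\Omega\wedge\Omega$ within $L^1$ distance $2\varepsilon\int\sigma$ of $\sigma$. The third bounds the $L^1$ norm of $\Omega$, however unevenly $\sigma$ is distributed.

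The next theorem says exactly when the class can be prescribed as well. Let $H_J^-\subset H^2(X;\mathbb R)$ consist of the classes of closed, $J$-anti-invariant forms. Let $h_J^-$ be its dimension and $H_J^+$ its orthogonal complement for the cup product. If $J$ is tamed, then $h_J^-\le b^{2+}-1$, so $H_J^-=0$ when $b^{2+}=1$. As in [T], an irreducible $J$-holomorphic subvariety is a closed set $C$ of finite, non-zero area, without isolated points, that is a connected $J$-holomorphic submanifold away from finitely many points. Its Poincaré dual is written $e_C$.

**Theorem 2**: *Suppose that $\omega$ tames $J$, and let $a\in H_J^+$ have $a^2>0$.*

- *Assume that $h_J^-=b^{2+}-1$. Then $a$ contains a compatible form if and only if $a\cdot[\omega]>0$ and $a\cdot e_C>0$ for all irreducible $J$-holomorphic subvarieties $C$. In that case, for every volume form $\sigma$ with $\int\sigma<a^2$, it contains one with $\Omega\wedge\Omega>\sigma$.*
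- *Assume that $h_J^-<b^{2+}-1$. Then there is a volume form $\sigma$ with $\int\sigma<a^2$ such that $a$ contains no compatible form with $\Omega\wedge\Omega>\sigma$.*

Letting $\varepsilon$ tend to zero gives a weak solution of (1.1).

**Theorem 3**: *With $\omega$ and $\sigma$ as in Theorem 1, there is a sequence of compatible forms that converges weakly to a closed, non-negative current $T$ of type 1-1 with the following properties.*

- *$[T]^2=\int\sigma$, and $[T]=[\omega]$ if $b^{2+}=1$.*
- *The absolutely continuous part $T_{ac}$ obeys (1.1) almost everywhere, and the sequence converges to $T_{ac}$ in measure.*
- *Every closed, non-negative current of type 1-1 in the class $[T]$ whose absolutely continuous part obeys (1.1) has absolutely continuous part $T_{ac}$.*

One would most like to take $\varepsilon=0$ in Theorem 1. For $b^{2+}=1$, this would follow from the a priori estimates that Donaldson conjectured in [D]. That conjecture is not settled here, and Theorem 3 does not claim that $T$ is smooth or that its singular part vanishes. The last theorem is a partial result toward it.

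**Theorem 4**: *Suppose that $\omega$ is compatible with $J$.*

- *There is $\gamma>0$, depending only on $(\omega,J)$, such that any compatible solution of (1.1) in the class $[\omega]$ has $L^{1+\gamma}$ norm bounded in terms of $\omega$, $J$ and the $C^2$ norm of $\log(\sigma/\omega\wedge\omega)$.*
- *Suppose also that $J$ is integrable and $b^{2+}=1$. Then $J$ has a $C^\infty$ neighborhood such that, for every $J'$ in it and every $\sigma$ with $\int\sigma=\int\omega\wedge\omega$, equation (1.1) has a unique smooth $J'$-compatible solution in $[\omega]$.*

The first bullet rules out concentration of solutions along a subvariety. A result like the second is in [W], but with a neighborhood that depends on $\sigma$. A neighborhood that works for all $\sigma$ was found in [TWY] under a curvature positivity hypothesis, which holds near the Fubini–Study metric.

The idea behind Theorem 1 is to minimize $a^2$ over the classes of compatible forms with $\Omega\wedge\Omega>\sigma$. Convex duality represents a minimizer by a current. An inequality for the self-intersection number of that current then forces the minimum to be $\int\sigma$.

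Section 1a states three propositions about such currents, and Section 1b deduces Theorems 1–3 from them. Sections 2 and 3 prove the propositions. Section 4 proves Theorem 4.

The closest earlier work is [O], and Sections 2 and 3 owe a great deal to it. The following all come from [O]: the lift of a separating functional to a closed current, the radial test forms, the $L^2$ bound on the anti-invariant part, the angular estimate, and the cut-off argument that splits off the part of positive density. They are proved again here, because they are needed for currents that are not exact. The additions are the volume term in Proposition 1.2, the identification of the split part with subvarieties, the minimization argument, and Section 4.

The use of duality goes back to Sullivan [Su] and Harvey–Lawson [HL]. Proposition 1.3 is an analogue of Siu's decomposition [Siu], and Theorem 3 of a theorem of Boucksom [Bo] for Kähler manifolds. The proof of Theorem 2 is modeled on the work of Buchdahl [B] and Lamari [La] on complex surfaces.

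The numerical criterion in Theorem 2 was asked for in [LZ] and [Z]. It is stated in the preprint [WWZ], with a proof that rests on the methods of [TWZZ]; the introduction to [O] reports difficulties with those methods. They are not used here. The revised version of [O] describes the classes of compatible forms in terms of the classes of taming forms.

In what follows, $c_0>1$ is a constant that may grow from line to line. It never depends on a point of $X$ or on a scale parameter. The $L^2$ norm and inner product are written $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$.

### a) Taming currents

*Part 1*: Real 2-forms split as $\wedge^{1,1}\oplus K$, the $J$-invariant and anti-invariant forms. Write $\upsilon_K$ for the component of $\upsilon$ in $K$. Let $F$ be the invariant part of $\omega$, and use the metric $F(\cdot,J\cdot)$, whose volume form is $dv=\frac12F\wedge F$. The self-dual forms are $\mathbb RF\oplus K$, and $\wedge^{1,1}=\mathbb RF\oplus\wedge^-$.

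The wedge product therefore has signature $(1,3)$ on $\wedge^{1,1}$, and the non-negative forms make up the closed forward light cone. For such a form, set $\delta(p)=(*(p\wedge p))^{1/2}$. The reversed Cauchy–Schwarz inequality reads

$$*(p\wedge p')\ge\delta(p)\,\delta(p'). \tag{1.2}$$

It gives $\delta(p+p')\ge\delta(p)+\delta(p')$. If $p$ is positive, equality holds only when $p'$ is a multiple of $p$.

The cup product is positive definite on $H_J^-$, so $H^2=H_J^+\oplus H_J^-$. Let $w$ be the $H_J^+$ component of $[\omega]$. It is the class of a taming form with invariant part $F$, so $0<w^2\le[\omega]^2$.

*Part 2*: A current is viewed as a 2-form with distribution coefficients, so that $T(\upsilon)=\int T\wedge\upsilon$. Call a closed current $T=P+Q$ *taming* if its $\wedge^{1,1}$ component $P$ is non-negative. No regularity is assumed for its $K$ component $Q$.

The current $P$ has measure coefficients. Write $P=p\,\mu$, where $\mu=P\wedge F$ is a finite measure and $p=\frac12F+p^-$ with $p^-\in\wedge^-$ and $|p^-|^2\le\frac12$. Define a second measure by

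$$\nu=\delta(p)\,\mu .$$

Call $T$ *diffuse* if $r^{-2}\mu(B_r(x))\to0$ as $r\to0$ for $\mu$-almost every $x$.

*Part 3*: Let $\sigma$ be a volume form or zero, and set $s=(*\sigma)^{1/2}$. Let $\mathcal A_\sigma$ be the set of classes of compatible symplectic forms with $\Omega\wedge\Omega>\sigma$.

**Proposition 1.1**: *The set $\mathcal A_\sigma$ is an open, convex subset of $H_J^+$. Let $\mathcal V\subset H_J^+$ be a non-empty affine subspace disjoint from $\mathcal A_\sigma$. Then there is a taming current $T$, with $P\ne0$ and $[T]\in H_J^+$, such that the function $a\mapsto a\cdot[T]$ is constant on $\mathcal V$ with value at most $\int s\,d\nu$.*

**Proposition 1.2**: *If $T$ is a taming current, then $Q$ is in $L^2$, and $\nu$ has an $L^2$ density, also written $\nu$. If $T$ is diffuse and $T'$ is any taming current, then*

$$[T]\cdot[T']\ge\langle\nu,\nu'\rangle+\langle Q,Q'\rangle .$$

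**Proposition 1.3**: *Every taming current can be written as $T=N+R$. Here $N=\sum c_iC_i$ is a countable sum, of finite mass, of irreducible $J$-holomorphic subvarieties with coefficients $c_i>0$. The current $R$ is taming and diffuse, and it has the same $Q$ and $\nu$ as $T$.*

The last two propositions give

$$[R]^2\ge\|\nu\|^2+\|Q\|^2\quad\text{and}\quad[R]\cdot[N]\ge0. \tag{1.3}$$

Since $[T]^2=[T]\cdot[N]+[R]\cdot[N]+[R]^2$, it follows that

$$[T]^2\ge\|\nu\|^2+\|Q\|^2\quad\text{if }[T]\cdot e_C\ge0\text{ for all }C. \tag{1.4}$$

### b) The proofs of Theorems 1–3

*Part 1*: This part recovers the theorem of [O] that compatible forms exist. Suppose that there are none. Proposition 1.1, with $\sigma=0$ and $\mathcal V=H_J^+$, gives a taming current with $P\neq0$ and $[T]=0$. Then $Q=0$ by (1.4), and so $0=T(\omega)=\mu(X)$, which is a contradiction. By scaling, every $\mathcal A_\sigma$ is non-empty.

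*Part 2*: This part proves the three bullets of Theorem 1. Set $V=\int\sigma=\|s\|^2$. On the closure of $\mathcal A_\sigma$ one has $a^2\ge V$. The function $a\cdot w$ bounds a multiple of the norm of $a$ there, because $\int\Omega\wedge F$ bounds the $L^1$ norm of a compatible form. So for each $t>0$, the function $a^2+2t\,a\cdot w$ attains a minimum on this closure.

Let $a$ be a minimizer and set $b=a+tw$. By convexity of $\mathcal A_\sigma$,

$$b\cdot a'\ge b\cdot a>0\quad\text{for all }a'\in\mathcal A_\sigma .$$

As $\mathcal A_\sigma$ is open, it misses the hyperplane $\{a':b\cdot a'=b\cdot a\}$. Apply Proposition 1.1 to this hyperplane. The resulting class $[T]$ is a multiple of $b$. The multiple is positive, because $T$ is positive on compatible forms. Rescale so that $[T]=b$.

Both $a$ and $w$ are non-negative on subvarieties, so (1.4) gives $\|\nu\|^2\le b^2$. Therefore

$$(a\cdot b)^2\le\langle s,\nu\rangle^2\le V\,b^2 .$$

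Substituting $b=a+tw$ turns this into

$$(a^2-V)(a^2+2t\,a\cdot w)+t^2(a\cdot w)^2\le t^2\,V\,w^2. \tag{1.5}$$

Both terms on the left are non-negative. Hence $a^2\le V+t^2w^2$ and $a\cdot[\omega]=a\cdot w\le(Vw^2)^{1/2}\le V$.

Take $t$ small, and choose a compatible form with square greater than $\sigma$ whose class is close to $a$. Rescale it to have total volume $V$. The result obeys the three bullets.

*Part 3*: This part proves Theorem 2. Suppose first that $h_J^-=b^{2+}-1$, so that $H_J^+$ has exactly one positive direction. The stated conditions on $a$ are clearly necessary. Assume that they hold, that $V=\int\sigma<a^2$, and that $a\notin\mathcal A_\sigma$. Take $\mathcal V=\{a\}$ in Proposition 1.1 and write $T=N+R$. By (1.3),

$$a\cdot[N]+a\cdot[R]\le\langle s,\nu\rangle\le V^{1/2}([R]^2)^{1/2}. \tag{1.6}$$

If the 1-1 part of $R$ vanishes, then $\nu=0$, $a\cdot[R]=0$ and $N\ne0$. This contradicts the first inequality in (1.6).

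Otherwise, $[R]$ pairs positively with the class of a compatible form. It lies in $H_J^+$ and has $[R]^2\ge0$, so it is a non-zero element of the closed light cone that contains $w$. The class $a$ is in the interior of this cone. Hence $a\cdot[R]>0$ and $(a\cdot[R])^2\ge a^2[R]^2$, which again contradicts (1.6). This proves the first bullet.

When $b^{2+}=1$, apply that bullet to $a=[\omega]$ and $(1-\varepsilon)\sigma$, with $\varepsilon<1$. This gives the last assertion of Theorem 1.

For the second bullet, one can assume that $a\in\mathcal A_0$. There is $v\in H_J^+$ with $v\cdot a=0$ and $v^2=a^2$. For small $t>0$, the class $a\cos t+v\sin t$ contains a compatible form $\Omega'$. Set $\sigma=(\cos t)^2\,\Omega'\wedge\Omega'$. If $\Omega$ is a compatible form in $a$ with $\Omega\wedge\Omega>\sigma$, then (1.2) gives

$$a^2\cos t=\int\Omega\wedge\Omega'>\cos t\int\Omega'\wedge\Omega'=a^2\cos t,$$

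which is absurd.

*Part 4*: This part proves Theorem 3. Let $\Omega_k$ be given by Theorem 1 with $\varepsilon=1/k$, in the class $[\omega]$ if $b^{2+}=1$. These forms have bounded mass. Pass to a subsequence that converges weakly to a current $T$. Then $[T]^2=V$, and $[T]$ is non-negative on subvarieties.

Write $\Omega_k=\delta_kq_k$ with $\delta(q_k)=1$. Since $\delta_k\ge(1-1/k)^{1/2}s$ and $\|\delta_k\|=\|s\|$, the functions $\delta_k$ converge to $s$ in $L^2$. It follows that

$$\int\delta_j\delta_k\big(*(q_j\wedge q_k)-1\big)\,dv=[\Omega_j]\cdot[\Omega_k]-\langle\delta_j,\delta_k\rangle\to0\quad\text{as }j,k\to\infty .$$

The function $*(q_j\wedge q_k)$ is the hyperbolic cosine of the distance between $q_j$ and $q_k$ in the hyperboloid $\{\delta=1\}$. So $\Omega_k$ converges in measure to a positive form $\Omega_\infty$ with $\delta(\Omega_\infty)=s$.

Fatou's lemma gives $T_{ac}\ge\Omega_\infty$. On the other hand, $\nu=\delta(T_{ac})$, and $\|\nu\|\le\|s\|$ by (1.4). Thus $T_{ac}=\Omega_\infty$.

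Finally, let $T'$ be a current as in the third bullet. Then $\delta(\frac12(T_{ac}+T'_{ac}))\ge s$, and (1.4) for $\frac12(T+T')$ forces equality almost everywhere. So $T'_{ac}$ is pointwise a multiple of $T_{ac}$, and (1.1) makes the two equal.

## 2. Intersection numbers

This section proves Propositions 1.1 and 1.2.

### a) Proof of Proposition 1.1

The operator $\mathcal L\kappa=(dd^*\kappa)_K$ on sections of $K$ is self-adjoint, with principal symbol $\frac12|\xi|^2$. Its kernel consists of the closed sections (see [Le]). Let $G$ be its Green's operator, and set

$$\Pi\upsilon=\upsilon-dd^*G\upsilon_K .$$

If $\upsilon$ is closed with class in $H_J^+$, then $\upsilon_K$ is orthogonal to the kernel of $\mathcal L$. So $\Pi\upsilon$ is a cohomologous form of type 1-1. Thus $H_J^+$ is the set of classes of closed forms of type 1-1, as was shown in [DLZ].

Let $\mathcal U$ be the set of smooth, positive forms of type 1-1 with $\delta>s$. It is open, and it is convex by (1.2). So $\mathcal A_\sigma$ is open and convex.

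The closed forms of type 1-1 with class in $\mathcal V$ make up an affine space that misses $\mathcal U$. The Hahn–Banach theorem gives a current $P\neq0$ of type 1-1 that has a constant value $m$ on this space and exceeds $m$ on $\mathcal U$. Adding a non-negative form preserves $\mathcal U$, so $P$ is non-negative.

Define $T(\upsilon)=P(\Pi\upsilon)$. This current has 1-1 part $P$. It is closed, because $P$ annihilates exact forms of type 1-1. It annihilates the closed sections of $K$, so $[T]\in H_J^+$. Moreover, $a\cdot[T]=m$ for $a\in\mathcal V$.

It remains to bound $m$. For $t>0$, set $q=(p+tF)/\delta(p+tF)$. Then $*(p\wedge q)\le\delta(p+tF)$. One can write

$$q=\big(\tfrac12(1+|q^-|^2)\big)^{1/2}F+q^-,$$

with $q^-$ a bounded Borel section of $\wedge^-$. Approximate $q^-$ in $L^1(\mu)$ by smooth sections. The same formula then defines smooth forms $q_j\to q$ with $\delta(q_j)=1$. Each $(s+t)q_j$ is in $\mathcal U$, so $m\le\int(s+t)\,\delta(p+tF)\,d\mu$. Now let $t\to0$.

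### b) Mass in small balls

For a complex line $L\subset T_xX$ with unit vector $e$, write $\upsilon(L)=\upsilon(e,Je)$. This equals $*(p_L\wedge\upsilon)$ for a form $p_L=\frac12F+p_L^-$ with $|p_L^-|^2=\frac12$. Diagonalizing $p$ gives a measure $\lambda$ on the bundle of complex lines that projects to $\mu$ and obeys $P(\upsilon)=\int\upsilon(L)\,d\lambda$.

Fix $r_0$ much less than the injectivity radius. Let $z$ denote normal coordinates centered at a point $x$. Given a line $L$ at the point $z$, let $z^\perp$ be the Euclidean component of $z$ orthogonal to $L$.

Set $d^c\phi=-d\phi\circ J$. A computation with Lie brackets gives $(dd^c\phi)_K=\mathcal N(d\phi)$, where

$$\mathcal N(\xi)(Y,Z)=-\tfrac12\,\xi\big(J\,\mathrm{Nij}(Y,Z)\big) \tag{2.1}$$

and $\mathrm{Nij}$ is the Nijenhuis tensor.

**Lemma 2.1**: *Each point of $X$ has a neighborhood that carries a compatible symplectic form. If $T$ is a taming current, then for all $x$ and $r$,*

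$$\mu(B_r(x))\le c_0\,\mu(X)\,r^2\quad\text{and}\quad\int_{0<|z|<r_0}\frac{|z^\perp|^2}{|z|^4}\,d\lambda\le c_0\,\mu(X),$$

*with $c_0$ independent of $T$.*

***Proof of Lemma 2.1***: Fix $\epsilon\in(0,r_0)$ and set $\rho=(\mathrm{dist}(x,\cdot)^2+\epsilon^2)^{1/2}$.

*Step 1*: Let $\kappa$ be a section of $K$ with $|\kappa|+\rho|\nabla\kappa|\le\rho^{-n}$, where $n$ is $\frac12$ or $1$. This step proves that

$$|dd^*G\kappa|\le c_0\,\rho^{-n}. \tag{2.2}$$

The $j$'th derivatives of the kernel of $G$ are bounded by $c_0\,\mathrm{dist}^{-2-j}$ for $j\le2$. Fix a point $y$ and set $t=\rho(y)$. Use a cut-off function to write $\kappa=\kappa'+\kappa''$, with $\kappa'$ supported in the ball of radius $t/c_0$ about $y$ and $\kappa''$ vanishing on the ball of half that radius.

Integrating the kernel bound gives $|dd^*G\kappa''|(y)\le c_0t^{-n}$ and $|G\kappa'|\le c_0t^{2-n}$. The function $\rho$ is comparable to $t$ on the ball, so the Schauder estimate there gives $|dd^*G\kappa'|(y)\le c_0t^{-n}$.

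*Step 2*: Up to an error $O(|d\phi|)$, the number $dd^c\phi(L)$ is the trace on $L$ of the Hessian of $\phi$. So, where $|z|<r_0$,

$$dd^c\log\rho\,(L)\ge\frac{2(\epsilon^2+|z^\perp|^2)}{\rho^4}-\frac{c_0}\rho\quad\text{and}\quad dd^c\rho\,(L)\ge\frac1\rho-c_0 .$$

Let $\chi$ be a cut-off function that equals 1 on $B_{r_0}(x)$ and has support in $B_{2r_0}(x)$. Set $\Theta=\Pi\,dd^c(\chi\log\rho+A\chi\rho)$, an exact form of type 1-1. By (2.1), the bound (2.2) applies to the first summand with $n=1$ and to the second with $n=\frac12$. For a large, fixed $A$, it follows that

$$\Theta(L)\ge2(\epsilon^2+|z^\perp|^2)\rho^{-4}-c_0\quad\text{on }B_{r_0}(x),$$

and that $|\Theta|\le c_0$ elsewhere.

For small $\epsilon$, the form $\Theta$ is positive near $x$. This is the first assertion. The identity $P(\Theta)=T(\Theta)=0$ gives

$$\int_{|z|<r_0}(\epsilon^2+|z^\perp|^2)\rho^{-4}\,d\lambda\le c_0\,\mu(X).$$

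Take $\epsilon=r$ for the first bound, and let $\epsilon\to0$ for the second.

### c) The heat kernel

From here to the end of Section 3, $c_0$ may depend on the currents involved.

Let $H_t=e^{-t\Delta}$ act on 2-forms, and let $h_t$ be the scalar heat kernel. Write $\ell=\mathrm{dist}(x,y)$, and let $\tau$ be parallel transport from $y$ to $x$ along a shortest geodesic. Set $e_t=t^{-1}e^{-\ell^2/8t}+t$. The short-time expansion of the heat kernel [BGV, Chapter 2] gives, for $t\le1$,

$$|H_t-h_t\tau|\le c_0e_t,\qquad(\ell+\sqrt t)^2h_t\le c_0e_t,\qquad h_t\ge c_0^{-1}t^{-2}\ \text{ if }\ell\le\sqrt t. \tag{2.3}$$

Set $m_t(x)=\int e_t(x,y)\,d\mu(y)$. Lemma 2.1 gives $m_t\le c_0$, and $\int m_t\,dv\le c_0t$. So $t^{-1/2}m_t$ is bounded in $L^2$ and tends to zero in $L^1$. Consequently,

$$t^{-1/2}m_t\to0\quad\text{weakly in }L^2. \tag{2.4}$$

The transport $\tau$ preserves the self-dual and anti-self-dual forms. Also, $|\tau F-F|\le c_0\ell$, so the inner product of $\tau F$ with $F$ is $2+O(\ell^2)$. Hence (2.3) gives, for taming currents $T$ and $T'$,

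$$|(H_tP)_K|\le c_0\,t^{-1/2}m_t \tag{2.5}$$

and

$$\int H_tP\wedge P'=\iint h_t\,\mathfrak a\;d\mu\,d\mu'+O\Big(\int m_t\,d\mu'\Big). \tag{2.6}$$

Here $\mathfrak a(x,y)$ is $\frac12$ minus the inner product of $p'^-(x)$ with $\tau p^-(y)$. Applying (1.2) to $p'(x)$ and $\frac12F+\tau p^-(y)$ shows that

$$\mathfrak a(x,y)\ge\delta(p'(x))\,\delta(p(y))\ge0. \tag{2.7}$$

**Lemma 2.2**: *If $T$ is a taming current, then $Q\in L^2$.*

***Proof of Lemma 2.2***: Let $\kappa$ be a section of $K$, and let $\kappa_0$ be its projection to the kernel of $\mathcal L$. The identity $T(dd^*G\kappa)=0$ gives $Q(\kappa)=Q(\kappa_0)-P(dd^*G\kappa)$. As $L^2_3\subset C^0$, both $P$ and $Q$ are in $L^2_{-3}$.

For $r\le1$, set

$$S=(1+r^2\Delta)^{-3}=\tfrac12\int_0^\infty u^2e^{-u}H_{ur^2}\,du .$$

Since $H_tT$ is closed and cohomologous to $T$,

$$[T]^2=\int SP\wedge P+2\langle SP,Q\rangle+\langle SQ,Q\rangle .$$

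The first term on the right is at least $-c_0$, by (2.6), (2.7) and the boundedness of the heat kernel for $t\ge1$. Likewise, (2.3) gives $\langle SP,P\rangle\le c_0r^{-2}$.

Let $\pi$ be the projection to $K$. As $\pi P=0$ and $\pi Q=Q$,

$$\langle SP,Q\rangle=\langle[S^{-1},\pi]\,SP,\,SQ\rangle .$$

The commutator is a linear combination of the operators $r^{2j}[\Delta^j,\pi]$ with $j=1,2,3$, and $[\Delta^j,\pi]$ has order $2j-1$. The spectral theorem gives $r^k\|SW\|_{L^2_k}\le c_0\langle SW,W\rangle^{1/2}$ for $k\le3$ and $W\in L^2_{-3}$. Therefore

$$|\langle SP,Q\rangle|\le c_0\,r\,\langle SP,P\rangle^{1/2}\langle SQ,Q\rangle^{1/2}\le c_0\langle SQ,Q\rangle^{1/2}.$$

So $\langle SQ,Q\rangle\le c_0$ for all $r$. Let $r\to0$.

### d) Proof of Proposition 1.2

Expand the identity $[T]\cdot[T']=\int H_tT\wedge T'$. The terms that pair $P$ with $Q'$, or $P'$ with $Q$, tend to zero by (2.4), (2.5) and Lemma 2.2. So (2.6) gives, as $t\to0$,

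$$[T]\cdot[T']=\iint h_t\,\mathfrak a\;d\mu\,d\mu'+\langle Q,Q'\rangle+O\Big(\int m_t\,d\mu'\Big)+o(1). \tag{2.8}$$

Take $T'=T$. The double integral is then bounded, and by (2.7) it is at least $\|e^{-t\Delta/2}\nu\|^2$. So $\nu\in L^2$. For general $T'$, (2.7) now shows that the lower limit of the double integral is at least $\langle\nu,\nu'\rangle$.

Suppose that $T$ is diffuse, and let $E$ be the set where $\mu$ has positive upper 2-density. Then $\mu(E)=0$, so $E$ has 2-dimensional Hausdorff measure zero [Si, Theorem 3.2]. Lemma 2.1 then gives $\mu'(E)=0$. Off $E$, the bounded functions $m_t$ tend to zero. Hence $\int m_t\,d\mu'\to0$, and the proposition follows.

One more consequence of (2.8) is needed. Let $L$ and $L'$ be complex lines at nearby points $x$ and $y$. Let $\alpha$ be the distance between their unit bivectors, in normal coordinates centered at $x$. Then $\alpha\le c_0(|p_L^--\tau p_{L'}^-|+\ell)$. When $T'=T$, the double integral in (2.8) equals $\frac12\iint h_t\,|p_L^--\tau p_{L'}^-|^2\,d\lambda\,d\lambda$. Taking $t=r^2$, and using (2.3) and Lemma 2.1, gives

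$$\iint_{\ell<r}\alpha^2\,d\lambda\,d\lambda\le c_0\,r^4. \tag{2.9}$$

## 3. Subvarieties: the proof of Proposition 1.3

The proof uses two results from geometric measure theory.

- [Si, Theorem 32.1]: A closed 2-current of finite mass is rectifiable, with real multiplicity, if its mass measure has positive upper 2-density almost everywhere.
- [RT]: If $J$ locally admits compatible symplectic forms, then a closed, integer multiplicity rectifiable 2-current whose oriented tangent planes are complex lines is a $J$-holomorphic curve, smooth away from isolated points.

Lemma 2.1 supplies the local symplectic forms.

Fix a smooth, non-increasing function $\eta\ge0$ on $[0,\infty)$ that is constant near $0$, vanishes on $[1,\infty)$, and has $\int_{\mathbb R^2}\eta(|z|)=1$. Write $\eta_r(z)=\eta(|z|/r)$, and set

$$\theta_r(x)=r^{-2}\int\eta(\mathrm{dist}(x,y)/r)\,d\mu(y).$$

This function is smooth, and $\theta_r+r|d\theta_r|\le c_0m_{r^2}$. The proof has four steps.

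*Step 1*: This step shows that $\theta=\lim_{r\to0}\theta_r$ exists everywhere. Use normal coordinates at $x$. Let $F_0$ be the constant form that equals $F$ at $x$, and set $\xi=F_0(z,\cdot)$.

The form $d(\eta_r\xi)$ is bounded and has type 1-1 for the constant structure $J|_x$. So its $K$ component is $O(r)$. Its value on a $J$-complex line is

$$2\eta_r+z\cdot\nabla\eta_r+O(r+r^{-2}|z^\perp|^2).$$

Now $r\partial_r\theta_r=-r^{-2}\int(2\eta_r+z\cdot\nabla\eta_r)\,d\mu$, and $\int_{B_r}|Q|\,dv\le c_0r^2$. So the identity $T(d(\eta_r\xi))=0$ gives

$$|\partial_r\theta_r(x)|\le c_0+c_0\,r^{-5}\int_{|z|<r}|z^\perp|^2\,d\lambda .$$

The right side is integrable in $r$ by Lemma 2.1, so the limit exists. Note that $\theta(x)=0$ if and only if $r^{-2}\mu(B_r(x))\to0$.

*Step 2*: This step shows that

$$\lim_{r\to0}\int\big|\,d\theta_r|_L\,\big|\,d\lambda=0. \tag{3.1}$$

Fix a line $L$ at $x$ and a unit vector $e\in L$. Choose normal coordinates at $x$ with $\partial_1=e$ and $\partial_2=Je$. Then $d\theta_r(e)=-r^{-2}\int\partial_1\eta_r\,d\mu$.

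Set $\zeta=r^{-1}(z_3^2+z_4^2)^{1/2}$, so that $|\partial_k\eta_r|\le c_0\zeta/r$ for $k=3,4$. On a line $L'$ at a point of $B_r(x)$, the form $dz_1\wedge dz_2$ has value $1+O(\alpha^2+r^2)$. The forms $dz_k\wedge dz_2$ with $k=3,4$ have value $O(\alpha)$. Therefore

$$\partial_1\eta_r=d(\eta_r\,dz_2)(L')+O\big(r^{-1}(\alpha^2+r^2+\alpha\zeta)\big).$$

Since $T$ annihilates $d(\eta_r\,dz_2)$,

$$|d\theta_r(e)|\le c_0\,r^{-3}\int_{B_r(x)}|Q|\,dv+c_0\,r^{-3}\int_{B_r(x)}(\alpha^2+r^2+\alpha\zeta)\,d\lambda .$$

Integrate this over $(x,L)$ with respect to $\lambda$. The first term contributes at most $c_0\int|Q|\,r^{-1}m_{r^2}\,dv$, which tends to zero by (2.4). The terms with $\alpha^2$ and $r^2$ contribute $O(r)$, by (2.9) and Lemma 2.1.

For the last term, fix the second point $y$. The number $r\zeta$ is comparable to $|z^\perp|$ for the line $L$ in normal coordinates centered at $y$. By Lemma 2.1, the integral of $r^{-2}\zeta^2$ over the lines $L$ based in $B_r(y)$ is uniformly bounded, and it tends to zero for each $y$. So $\iint\zeta^2=o(r^2)$. By (2.9) and Cauchy–Schwarz, $\iint\alpha\zeta=o(r^3)$. This proves (3.1).

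*Step 3*: Let $\phi$ be a smooth function with $\phi(0)=0$, and let $\beta$ be a 1-form. Then $T$ annihilates

$$\phi(\theta_r)\,d\beta+\phi'(\theta_r)\,d\theta_r\wedge\beta .$$

This form is bounded by a multiple of $r^{-1}m_{r^2}$, so its pairing with $Q$ tends to zero by (2.4). The pairing of its second term with $P$ tends to zero by (3.1). In the limit, $P(\phi(\theta)\,d\beta)=0$.

Thus $\phi(\theta)P$ is closed. By bounded convergence, so are $1_{\{\theta>t\}}P$ and $Z_t=\theta^{-1}1_{\{\theta>t\}}P$ for each $t>0$.

*Step 4*: By the differentiation theorem for measures, the mass measure of $Z_t$ has positive 2-density almost everywhere. So $Z_t$ is rectifiable. Its oriented tangent planes are complex lines, because it is non-negative and of type 1-1.

At almost every point of $\{\theta>t\}$, the rescalings of $\mu$ converge to a multiple of the area measure on the tangent plane. The normalization of $\eta$ makes this multiple equal to $\theta$. So $Z_t$ has multiplicity one. By [RT], it is a finite sum of irreducible $J$-holomorphic subvarieties.

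The current $\theta Z_t$ is also closed. So $\theta$ is almost everywhere constant on each of these subvarieties. Letting $t\to0$ shows that $N=1_{\{\theta>0\}}P$ has the required form. The remainder $R=T-N$ is closed, and its 1-1 part is $1_{\{\theta=0\}}P$, so it is taming and diffuse. It has the same $\nu$ as $T$ because $\delta(p_L)=0$.

## 4. The exact equation: the proof of Theorem 4

In this section $\omega=F$ is compatible, and $\Omega$ is a smooth compatible solution of (1.1) in the class $[\omega]$. Set $u=*(\Omega\wedge F)$, which is comparable to $|\Omega|$. Lemma 2.1 applies to $\Omega$, with $\mu=u\,dv$ and $\mu(X)=[\omega]^2$. The constant $c_0$ depends only on $(\omega,J)$, while $c_\sigma$ may also depend on the $C^2$ norm of $\log(\sigma/\omega\wedge\omega)$.

### a) A potential with bounded remainder

**Lemma 4.1**: *One can write $\Omega=F-dd^cf+d\beta$, with $f\ge-c_0$, $\|f\|_{L^1}\le c_0$, and $|\beta|\le c_0\|\mathcal N\|_{C^k}$ for a universal integer $k$.*

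***Proof of Lemma 4.1***: Let $\mathbb G$ be the Green's operator of the Hodge Laplacian. An exact 2-form $\upsilon$ equals $2dd^*\mathbb G\upsilon^+$, where $\upsilon^+$ is its self-dual part. As $F$ is harmonic, $\Omega-F=dd^*\mathbb G(uF)$.

Write $\mathbb G(uF)=fF+\kappa$ with $\kappa$ in $K$, and set $\beta=d^*\kappa$. Since $d^*(fF)=-d^cf$, this gives the stated formula. The operator $u\mapsto f$ is pseudodifferential with principal symbol $|\xi|^{-2}$. Its kernel is integrable and bounded below, which gives the bounds on $f$.

The $K$ component of the formula says that $\mathcal L\kappa=\mathcal N(df)$, so $\beta=d^*G\mathcal N(df)$. Thus $u\mapsto\beta$ is a classical pseudodifferential operator of order $-2$. Its principal symbol is a constant times $\mathfrak q(\xi)/|\xi|^4$, where $\mathfrak q(\xi)$ is the contraction of $\mathcal N(\xi)$ with the vector dual to $\xi$.

The identity $\mathrm{Nij}(JY,Z)=-J\,\mathrm{Nij}(Y,Z)$ and (2.1) imply that $\mathfrak q(J\xi)=-\mathfrak q(\xi)$. So each component of $\mathfrak q$ is the real part of a holomorphic quadratic polynomial. In particular it is harmonic, and $\mathfrak q/|\xi|^4$ is a multiple of its own Fourier transform. In normal coordinates at $x$, the kernel of $u\mapsto\beta(x)$ is therefore a constant times $\mathfrak q(z)/|z|^4$, plus a term bounded by $c_0\|\mathcal N\|_{C^k}/|z|$.

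Lemma 2.1 gives $\int|z|^{-1}d\mu\le c_0$, which handles the second term. For the first, it is enough to prove that

$$\Big|\int\chi\,\mathfrak h(z)\,|z|^{-4}\,d\mu\Big|\le c_0 \tag{4.1}$$

when $\mathfrak h$ is a holomorphic quadratic polynomial of norm one and $\chi$ is a fixed cut-off function.

Use the constant structure $J|_x$ to define the 1-form $\vartheta=i\,\mathfrak h\,|z|^{-4}\,\partial|z|^2$. Because $\mathfrak h$ is holomorphic, a line $L$ that is complex for $J|_x$ has

$$d\vartheta(L)=2\,\mathfrak h\,|z|^{-4}-4\,\mathfrak h\,|z^\perp|^2\,|z|^{-6}.$$

For a $J$-complex line, the same holds with an error $O(|z|^{-1})$. As $\Omega$ is smooth and $|\vartheta|\le c_0/|z|$, Stokes' theorem gives $\int\Omega\wedge d(\chi\vartheta)=0$. So the left side of (4.1) is at most $c_0\int(|z^\perp|^2|z|^{-4}+|z|^{-1})\,d\lambda$, integrated over the support of $\chi$. This is bounded by Lemma 2.1.

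### b) The integral estimate

The Laplacian inequality of Tosatti, Weinkove and Yau [TWY, Section 3] says, in the present notation, that

$$dd^c\log u\wedge\Omega\ge-(c_1u+c_\sigma)\,dv, \tag{4.2}$$

where $c_1$ depends only on the curvature and Nijenhuis tensor of $(\omega,J)$.

Set $A=c_1+2$ and $\psi=\log u+Af$. Lemma 4.1, (1.1) and (4.2) give

$$dd^c\psi\wedge\Omega\ge(2u-c_\sigma)\,dv+A\,d\beta\wedge\Omega .$$

Fix $\gamma>0$ with

$$\gamma A^2\sup|\beta|^2\le2. \tag{4.3}$$

By Lemma 4.1, such a $\gamma$ can be chosen to depend only on $(\omega,J)$. Introduce

$$I=\int e^{\gamma\psi}\,dv,\qquad M=\int e^{\gamma\psi}u\,dv,\qquad E=\int e^{\gamma\psi}\,d\psi\wedge d^c\psi\wedge\Omega .$$

Multiply the differential inequality by $e^{\gamma\psi}$ and integrate by parts. The eigenvalues of $\Omega$ are at most $u$, so Cauchy–Schwarz gives

$$\gamma E+2M\le c_\sigma I+\gamma A\sup|\beta|\,(EM)^{1/2}.$$

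By (4.3), this implies that $\frac12\gamma E+M\le c_\sigma I$.

The eigenvalues of $\Omega$ are also at least $1/(c_\sigma u)$. Hence

$$\int|d\,e^{\gamma\psi}|\,dv\le c_\sigma(EM)^{1/2}\le c_\sigma I,$$

with $c_\sigma$ now allowed to depend on $\gamma$. The Sobolev inequality bounds the $L^{4/3}$ norm of $e^{\gamma\psi}$ by $c_\sigma I$.

The functions $u$ and $f$ are bounded in $L^1$, so the set $\{\psi>t\}$ has volume at most $c_0/t$. Hölder's inequality then gives $I\le c_0e^{\gamma t}+c_\sigma t^{-1/4}I$. A large choice of $t$ bounds $I$, and so bounds $M$. As $f\ge-c_0$,

$$\int u^{1+\gamma}\,dv\le c_\sigma. \tag{4.4}$$

This proves the first bullet of Theorem 4.

### c) Near a Kähler structure

Suppose that $b^{2+}=1$ and that $(\omega,J)$ is Kähler. For $J'$ near $J$, the operator $\mathcal L$ is invertible. So $\Pi\omega$ is a $J'$-compatible form that is close and cohomologous to $\omega$. Use it as the reference form.

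The Green's operators vary continuously with $J'$, since the kernels of the operators they invert have constant dimension. So $c_0$ and $c_1$ can be chosen uniformly near $J$, while $\mathcal N\to0$ as $J'\to J$. By Lemma 4.1, there is a neighborhood of $J$, independent of $\sigma$, on which (4.3) holds with $\gamma=4$. On this neighborhood, (4.4) bounds $u$ in $L^5$.

Multiply (4.2) by $u^{n-1}$ and integrate by parts. Since $u\ge c_\sigma^{-1}$, the lower bound on the eigenvalues of $\Omega$ gives

$$\int|d\,u^{(n-2)/2}|^2\,dv\le c_\sigma n\int u^n\,dv\quad\text{for }n\ge5 .$$

The Sobolev inequality then gives

$$\|u\|_{L^{2n-4}}\le(c_\sigma n)^{1/(n-2)}\,\|u\|_{L^n}^{\,n/(n-2)}.$$

Iterating with $n=4+2^j$ for $j=0,1,\dots$ bounds $\sup u$. It is proved in [TWY] that such a bound implies bounds on all derivatives of $\Omega$.

Now join the square of the reference form to $\sigma$ by a line segment of volume forms. The estimates show that the set of points on the segment where (1.1) is solvable is closed.

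This set is also open. The linearization of the equations at a solution $\Omega$ is the operator $d^+$ for the metric $\Omega(\cdot,J'\cdot)$. Because $b^{2+}=1$, this operator maps onto the self-dual forms that are $L^2$-orthogonal to $\Omega$, and this is what the implicit function theorem requires. So (1.1) has a solution. It is unique by the third bullet of Theorem 3.
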